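\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{hyp}[thm]{Hypothesis}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\van}{\mathrm{van}}

\title[Vortices and Frobenius structures]{Vortices and overconvergent Frobenius structures on quantum connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bai, Pomerleano and Seidel conjectured that the quantum connection of a monotone symplectic manifold has an overconvergent Frobenius structure whose constant term is the $p$-adic Gamma class. They proved this for toric Fano varieties and Grassmannians. We prove it, at every odd prime, for all projective anticanonical GIT quotients of vector spaces on whose semistable locus the group acts freely, for all flag varieties of types $A$, $B$, $C$, and for a large class of Fano complete intersections. We express the Frobenius structure by integrals over $\mu_p$-fixed loci in moduli spaces of vortices. No sphere bubbles off in these spaces, so their virtual classes are defined over ${\mb Z}$, and this gives the convergence.
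\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $X$ be a Fano manifold of complex dimension $n$, and let $H=H^*(X;{\mb Q})$, with Poincar\'e pairing $(\cdot,\cdot)$. Write $*_q$ for the small quantum product, in which a curve of class $\beta$ has weight $q^{c_1(\beta)}$. The quantum connection is
\[
q\partial_q+A(q),\qquad A(q)=c_1(X)*_q .
\]
Over ${\mb C}$, the Gamma conjectures \cite{GGI} relate its behavior at $q=\infty$ to a characteristic class built from Euler's Gamma function. Bai, Pomerleano and Seidel \cite{BPS} proposed a $p$-adic counterpart, which we now recall.

Fix an odd prime $p$, and let $v$ be the valuation of ${\mb C}_p$ with $v(p)=1$. The Taylor series of Morita's function $\Gamma_p$ at the origin defines a class $\Gamma_p(TX)=\prod_i\Gamma_p(x_i)$, where the $x_i$ are the Chern roots of $TX$. Choose $\sqrt p$, let $p^{-\deg}$ act on $H^j(X)$ by $p^{-j/2}$, and put
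\[
B=\Gamma_p(TX)\cup p^{-\deg},\qquad F(q)=-q^p/p .
\]
If $\pi^{p-1}=-p$ and $q=\pi t$, then $F$ is the map $t\mapsto t^p$. There is a unique power series $\Phi=\sum_{k\ge0}\Phi_kq^k$ with coefficients in ${\rm End}(H\otimes{\mb C}_p)$ such that
\begin{equation}\label{eq:frob}
q\partial_q\Phi+A(q)\,\Phi=p\,\Phi\,A(F(q)),\qquad \Phi_0=B .
\end{equation}

\begin{conj}[\cite{BPS}]\label{conj}
The Frobenius structure $\Phi$ is overconvergent. That is, its radius of convergence in the variable $t$ is greater than $1$.
\end{conj}

The conjecture is made in \cite{BPS} for all closed monotone symplectic manifolds. With the opposite sign convention for the connection, one replaces $\Gamma_p(TX)$ by its inverse and obtains an equivalent statement.

\subsection{The problem of denominators}

To find $\Phi_k$ from (\ref{eq:frob}), one inverts an operator of the form $k+(\text{nilpotent})$. Powers of $k!$ therefore appear in the denominators, and the conjecture asserts that they largely cancel for this particular $\Phi_0$. The cancellation is hard to see in Gromov--Witten theory. The solutions of the connection are integrals over spaces of stable maps, and multiple covers make these spaces orbifolds, with virtual classes defined only over ${\mb Q}$.

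The cases proved in \cite{BPS} are toric Fano varieties, where one can apply Dwork's theory to the mirror Laurent polynomial, and Grassmannians, which reduce to projective spaces.

\subsection{Frobenius structures in the gauged model}

We consider Fano manifolds of the form $X=W/\!\!/G$. Here $G$ is a connected reductive group, and $W$ is a complete intersection in a representation $V$, cut out by an equivariant map to a representation $U$. The polarization is the anticanonical character, and $G$ acts freely on the semistable locus. The precise conditions are in Hypothesis \ref{hyp}.

\begin{thm}\label{main}
Let $X$ satisfy Hypothesis \ref{hyp}, and assume one of the following.
\begin{enumerate}
\item[(A)] The Kirwan map $H^*(BG;{\mb Q})\to H$ is surjective. This is automatic when $U=0$.
\item[(B)] $G$ acts freely on $V^{\sst}$ with projective quotient $Y$, the representation $U$ is a sum of $r\ge1$ characters that descend to very ample line bundles on $Y$, the set $V\setminus V^{\sst}$ has codimension greater than $r$, and $n\geq 1$.
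\end{enumerate}
Then for each odd prime $p$ there is a constant $C$ such that all matrix entries of $\Phi_k$ have valuation at least
\[
-\frac{2p-1}{p^2(p-1)}\,k-C .
\]
Hence $\Phi$ converges for $|t|<p^{(p-1)/p^2}$, and Conjecture \ref{conj} holds for $X$.
\end{thm}

\begin{cor}\label{cor}
Conjecture \ref{conj} holds at all odd primes for:
\begin{enumerate}
\item moduli spaces of representations of acyclic quivers with the canonical stability condition, whenever semistable equals stable;
\item all flag varieties of types $A$, $B$ and $C$;
\item smooth complete intersections of ample divisors $D_1,\dots,D_r$ in a smooth projective toric variety $Y$ with $-K_Y-\sum D_i$ ample, and in particular all Fano complete intersections in projective space;
\item smooth complete intersections in ${\rm Gr}(k,N)$ of at most $N-k$ hypersurfaces of total degree less than $N$.
\end{enumerate}
\end{cor}

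The first class contains the fine Kronecker moduli spaces and the spaces of an odd number of points on ${\mb P}^1$ (see \cite{FRS}). The last two contain the cubic and quartic threefolds, the cubic fourfold, and the ordinary Gushel--Mukai threefolds and fourfolds.

\subsection{Lagrange multipliers}

The method comes from gauged Floer theory. Following a proposal of Cieliebak, Gaio and Salamon \cite{CGS}, Xu \cite{Xu} replaces the action functional of a symplectic quotient by a Lagrange multiplier functional on the loop space of the aspherical manifold upstairs. Its flow lines are vortices. Since no spheres bubble off, there are no multiple covers of spheres to perturb, and his counts are integers even when the quotient is not semi-positive.

We apply this principle to vortices on the sphere, equivariantly with respect to rotation. A rotation-invariant vortex carries a cocharacter $d$ of $G$ at each pole, which plays the role of the Lagrange multiplier. Running $p$ times around a loop replaces $d$ by $pd$. We show that this substitution is the Frobenius map, and that $\Gamma_p(TX)$ is the factor by which it changes the equivariant Euler class.

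\subsection{The advantage of integral virtual classes}

The vortices whose multiplier at the pole $0$ is divisible by $p$ are the rotation-fixed points of a larger compact space. That space is a union of components of the $\mu_p$-fixed locus. In degree $k$ it has virtual dimension $k/p+O(1)$, its virtual class is integral, and its normal weights are prime to $p$. The only unbounded denominators left are those in the Taylor series of $\Gamma_p$, and they cost at most $\frac{2p-1}{p(p-1)}$ in valuation per dimension. This explains the exponent in Theorem \ref{main}.

The simplest model is $G={\mb C}^*$ acting on $V={\mb C}$, so that $X$ is a point. The vortices of degree $k$ form ${\mb P}^k$, the relevant fixed component is ${\mb P}^{\lfloor k/p\rfloor}$, and our integrals are the coefficients of Dwork's exponential $\exp(-q-q^p/p)$.

\subsection{Comparison with earlier work}

The closest result we know is that of \cite{BPS}. For complete intersections in projective space, the ambient part of the connection is hypergeometric, and Frobenius structures on hypergeometric equations go back to Dwork (see Kedlaya \cite{Ke}). Xu and Zhu \cite{XZ} constructed Frobenius structures on Bessel connections, which include the quantum connections of minuscule flag varieties by Lam and Templier \cite{LT}. For Calabi--Yau operators, $p$-adic zeta values in the constant term were predicted by Candelas, de la Ossa and van Straten \cite{COS}, and established for certain families by Beukers and Vlasenko \cite{BV}.

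Rotation of the domain by $\mu_p$ underlies the quantum Steenrod and Adams operations (see Lee \cite{Lee} and Bai--Lee \cite{BL}), as well as the work of Givental and Tonita \cite{GT}. The localization arguments of Sections \ref{sec3} and \ref{sec4} are those of Givental \cite{Gi} and of Ciocan-Fontanine and Kim \cite{CK1,CK2}. To pass from vortices to stable maps we use Zhou's wall-crossing theorem \cite{Zh}. The new step is Section \ref{sec5}.

We do not prove Conjecture \ref{conj} for arbitrary monotone manifolds, and we do not treat $p=2$.

\subsection{Organization and conventions of this paper}

Section \ref{section2} contains the setup. Section \ref{sec3} describes the moduli spaces of vortices and their fixed loci, and Section \ref{sec4} compares them with the quantum connection. Section \ref{sec5} proves the $p$-adic estimate. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{sec6}.

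Degrees and dimensions are complex, except in the notation $H^j$. The variables $q$ and $z$ have degree $1$. We write characters additively, and we extend scalars to ${\mb C}_p$ without comment.

\section{Basic setup and outline of the proof}\label{section2}

\subsection{The quotient}

Let $G$ be a connected complex reductive group with Lie algebra ${\mf g}$. Let $\Lambda$ be the cocharacter lattice of a maximal torus, and $\Lambda^+$ the set of dominant cocharacters.

\begin{hyp}\label{hyp}
We are given representations $V,U$ of $G$ and an equivariant polynomial map $s:V\to U$. The scheme $W=s^{-1}(0)$ is reduced and irreducible, of codimension $\dim U$. With respect to the character
\[
\theta=\det V-\det U,
\]
the semistable locus $W^{\sst}$ is nonempty and smooth, $G$ acts freely on it, and $X=W^{\sst}/G$ is projective.
\end{hyp}

Here $w$ is semistable if $f(w)\ne0$ for some polynomial $f$ with $f(gw)=\theta(g)^mf(w)$ and $m\ge1$. The virtual representation
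\[
{\mc T}=V-U-{\mf g}
\]
descends to the class of $TX$. Thus $\theta$ descends to $-K_X$, and $X$ is Fano. Sums and products over $\tau\in{\mc T}$ run over the weights of ${\mc T}$ with their signed multiplicities. In particular $\sum_\tau1=n$ and $\sum_\tau\tau=\theta$.

We identify $R=H^*(BG;{\mb Q})$ with the ring of Weyl-invariant polynomials in a variable $\sigma\in\Lambda\otimes{\mb Q}$. Each element of $R$ is a rational polynomial in Chern classes of representations. Let $\kappa:R\to H$ be the Kirwan map, and put $H_0=\kappa(R)$. The map $\kappa$ is onto when $U=0$ \cite{Ki,ES}.

In case (A) we put $H_{\van}=0$. In case (B), $H_0$ is the image of $H^*(Y)$. Conjecture \ref{conj} is deformation invariant, so we may take the equations of $X$ to be general. Lefschetz theory \cite[Chapters 2 and 3]{Vo} then gives an orthogonal decomposition
\begin{equation}\label{eq:lef}
H=H_0\oplus H_{\van},\qquad H_{\van}\subset H^n(X),
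\end{equation}
where $H_{\van}$ is zero or absolutely irreducible under the monodromy of a Lefschetz pencil. In both cases the pairing is nondegenerate on $H_0$.

\subsection{The fundamental solution}

Define $L(q,z)\in{\rm End}(H)[z^{-1}][[q]]$ in terms of Gromov--Witten invariants by
\begin{equation}\label{eq:L}
(Lx,y)=(x,y)+\sum_{\beta\neq0}q^{c_1(\beta)}\Big\langle x,\frac{y}{z-\psi}\Big\rangle_{0,2,\beta}.
\end{equation}
It satisfies (see \cite{Gi} and \cite[\S2.2]{IK})
\begin{equation}\label{eq:Lprop}
zq\partial_qL+c_1L=LA,\qquad (L(q,z)x,L(q,-z)y)=(x,y),
\end{equation}
where $c_1$ acts by cup product. Since $c_1B=pBc_1$, the first equation shows that the solution of (\ref{eq:frob}) is
\begin{equation}\label{eq:Phi}
\Phi(q)=L(q,1)^{-1}\,B\,L(F(q),1).
\end{equation}

We will also use that $A(1)$ preserves the lattice of integral classes in $H$. This holds because three-point invariants of monotone symplectic manifolds are integers \cite{MS} and agree with the algebraic ones \cite{Si1}.

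\subsection{The $p$-adic Gamma function}

Put
\[
\lambda=\frac{2p-1}{p(p-1)},\qquad E(q)=\exp\Big(q+\frac{q^p}p\Big)=\sum_{k\geq 0} b_kq^k .
\]
Since $p$ is odd, $\lambda<1$. Dwork's estimate (see \cite[Chapter VII]{Ro}) states that $v(b_k)\ge-\lambda k/p$.

\begin{defn}
A series $\sum c_kq^k\in{\mb C}_p[[q]]$ is of \emph{Dwork type} if $v(c_k)+\lambda k/p$ is bounded below.
\end{defn}

These series form a ring. It contains all polynomials, as well as $E(q)$ and $E(q)^{-1}=E(-q)$. Theorem \ref{main} says that the entries of $\Phi$ are of Dwork type.

Recall that $\Gamma_p$ is the continuous function on ${\mb Z}_p$ with $\Gamma_p(m)=(-1)^m\prod_{0<j<m,\ p\nmid j}j$ for integers $m\ge0$. The following lemma is classical.

\begin{lemma}\label{gamma}
On $p{\mb Z}_p$ we have $\Gamma_p(y)=\sum_m\gamma_my^m$ with $v(\gamma_m)\ge-\lambda m$, and
\begin{equation}\label{eq:gamma}
\Gamma_p(y+p)=-\Gamma_p(y)\prod_{j=1}^{p-1}(y+j),\qquad \Gamma_p(y)\Gamma_p(-y)=1 .
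\end{equation}
\end{lemma}

\begin{proof}
The first identity follows from the definition by continuity. It shows that $\Gamma_p(y)\Gamma_p(-y)$ has period $p$, which gives the second. Now compare the coefficients of $q^{pm}$ in $e^q=E(q)e^{-q^p/p}$. This gives
\[
\Gamma_p(-pm)=\frac{(-p)^mm!}{(pm)!}=\sum_{k=0}^m b_{pk}\,(-p)^k\frac{m!}{(m-k)!}.
\]
So the expansion $\Gamma_p(y)=\sum_kb_{pk}\,y(y+p)\cdots(y+(k-1)p)$ holds for $y=-pm$. It converges uniformly on $p{\mb Z}_p$, and hence holds there. For $k\ge m$, the coefficient of $y^m$ in the $k$-th term has valuation at least $-\lambda k+k-m\ge-\lambda m$.
\end{proof}

The series converges on a disc containing $p{\mb Z}_p$. We may therefore evaluate it, and use (\ref{eq:gamma}), at the sum of a multiple of $p$ and a nilpotent class.

\subsection{Outline of the proof}

To each $a\in R$ we attach a series $I_a(q,z)$ which counts rotation-invariant vortices. Theorem \ref{thm4} shows that these series are the columns of $L|_{H_0}$, up to a polynomial change of basis and a factor $e^{cq/z}$ with $c\in{\mb Z}$. By (\ref{eq:Phi}), it then suffices to estimate the pairings $(BI_a(F(q),1),I_b(q,-1))$. This is done in Theorem \ref{thm5}.

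\section{The moduli space of vortices}\label{sec3}

In this section we recall the algebraic form of the moduli space of vortices on the sphere, and we apply localization for the rotation action.

\subsection{Compactness and integrality}

Let $Q_k$ be the moduli space of pairs $(P,u)$ of the following kind. Here $P$ is a principal $G$-bundle on ${\mb P}^1$ whose line bundle associated with $\theta$ has degree $k$, and $u$ is a section of $P\times_GW$ which generically lies in $W^{\sst}$. These pairs are called quasimaps. They correspond to vortices under the Hitchin--Kobayashi correspondence \cite{Mu}, though we will not need this.

By \cite[\S7.2]{CKM}, the pairs of a given class form a proper Deligne--Mumford stack with a perfect obstruction theory. If ${\mc P}$ is the universal bundle and $\varpi:Q_k\times{\mb P}^1\to Q_k$ is the projection, then the virtual tangent bundle has class
\[
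T^{\vir}=R\varpi_*({\mc P}\times_G{\mc T}),
\]
of rank $n+k$. Only finitely many classes occur for each $k$, as Lemma \ref{finite} and Proposition \ref{fixed} below also show.

The domain is always ${\mb P}^1$ itself. An automorphism of $(P,u)$ is trivial wherever $u$ is semistable, hence everywhere. So $Q_k$ is a proper \emph{algebraic space}. For such spaces, virtual classes and equivariant Chow groups are defined over ${\mb Z}$ \cite{BF,Kr,EG}. Pushing forward to a point gives the following fact.

\begin{lemma}\label{integral}
Let a one-dimensional torus, with equivariant parameter $z$, act on a proper algebraic space with an equivariant perfect obstruction theory of virtual dimension $D$. Consider a monomial of degree $m$ in Chern classes of equivariant vector bundles. Its integral over the virtual class is an integer multiple of $z^{m-D}$, and is zero if $m<D$.
\end{lemma}

Let ${\mb T}={\mb C}^*$ rotate ${\mb P}^1$, with tangent weight $z$ at $0$. It acts on $Q_k$, and the action lifts canonically to ${\mc P}$. We write ${\mc P}_0$ and ${\mc P}_\infty$ for the restrictions of ${\mc P}$ to the two poles. Each $a\in R$ gives equivariant classes $a({\mc P}_0)$ and $a({\mc P}_\infty)$. Twisting by a large multiple of $\infty\in{\mb P}^1$ shows that $T^{\vir}$ is a difference of equivariant vector bundles.

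\subsection{The fixed loci}

For $d\in\Lambda$, let $V_{d\ge0}$ be the sum of the weight spaces of $V$ on which $d$ is nonnegative. Define $U_{d\ge0}$ and ${\mf g}_{d\ge0}$ in the same way, and let $G_d$ be the parabolic subgroup with Lie algebra ${\mf g}_{d\ge0}$. Put
\[
Z_d=(W^{\sst}\cap V_{d\ge0})/G_d,\qquad \ev:Z_d\to X .
\]
This is a closed subscheme of the flag bundle $W^{\sst}/G_d$, so it is projective. It is the semistable part of the zero locus of $s:V_{d\ge0}\to U_{d\ge0}$ on the smooth stack $[V_{d\geq0}/G_d]$. It therefore has a virtual class $[Z_d]^{\vir}$, of dimension
\[
n-\nu(d),\qquad \nu(d)=\sum_{\tau\in{\mc T},\ \tau(d)<0}1 .
\]
Both $Z_d$ and $[Z_d]^{\vir}$ depend only on the ray through $d$. Any power series in $\sigma$ that is invariant under the stabilizer of $d$ in the Weyl group defines a cohomology class on $Z_d$.

\begin{lemma}\label{finite}
If $Z_d\ne\emptyset$ and $d\ne0$, then $\theta(d)>0$. For each $k$, only finitely many such $d$ have $\theta(d)=k$.
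\end{lemma}

\begin{proof}
Let $w\in W^{\sst}\cap V_{d\ge0}$, and let $f$ be a semi-invariant of weight $m\theta$ with $f(w)\neq0$. As $x\to0$, the point $d(x)w$ has a limit, and $f(d(x)w)=x^{m\theta(d)}f(w)$. So $\theta(d)\ge0$. If $\theta(d)=0$, the limit is semistable and fixed by $d$, which forces $d=0$.

The set of $d$ with $Z_d\ne\emptyset$ is the set of lattice points in finitely many closed rational polyhedral cones, one for each possible set of weights occurring in $w$. Since $\theta$ is positive on each cone away from $0$, the second claim follows.
\end{proof}

For $m\in{\mb Z}$ and $d\in\Lambda$, define
\[
\langle x\rangle_m=\begin{cases}\prod_{j=1}^m(x+jz),&m\ge0,\\[0.1cm] \prod_{j=m+1}^{-1}(x+jz)^{-1},&m<0,\end{cases}
\qquad e_d(\sigma,z)=\prod_{\tau\in{\mc T}}\langle\tau(\sigma)\rangle_{\tau(d)} .
\]

\begin{prop}[{cf.\ \cite[\S4]{CK1}, \cite{We}}]\label{fixed}
The ${\mb T}$-fixed locus of $Q_k$ is the disjoint union of the schemes $Z_d\times_XZ_{d'}$, over $d,d'\in\Lambda^+$ with $\theta(d)+\theta(d')=k$. On $Z_d\times_XZ_{d'}$ the following hold.
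\begin{enumerate}
\item The virtual class is the refined pull-back of $[Z_d]^{\vir}\times[Z_{d'}]^{\vir}$ along the diagonal of $X$.
\item The virtual normal bundle has Euler class $e_d(\sigma,z)\,e_{d'}(\sigma',-z)$, where $\sigma'$ refers to the second factor.
\item ${\mb T}$ acts on ${\mc P}_0$ through $d$, and $a({\mc P}_0)=a(\sigma+dz)$, $a({\mc P}_\infty)=a(\sigma'-d'z)$.
\end{enumerate}
\end{prop}

\begin{proof}
A fixed pair $(P,u)$ has a unique equivariant structure. On the affine chart around $0$ it is isomorphic to the section $x\mapsto d(x)w$ of the trivial bundle. Here $d\in\Lambda^+$ is unique, and $w\in W^{\sst}\cap V_{d\ge0}$ is unique up to $G_d$. The same holds around $\infty$, and the two halves glue uniquely when they define the same point of $X$. This description is valid in families, and it gives the fixed locus and (3).

Let ${\mc E}_0,{\mc E}_1,{\mc E}_\infty$ be the restrictions of ${\mc P}\times_G{\mc T}$ to $0,1,\infty\in{\mb P}^1$, so that ${\mc E}_1=TX$. Localization in the $K$-theory of ${\mb P}^1$ gives
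\[
T^{\vir}=TX+\frac{{\mc E}_0-{\mc E}_1}{1-e^{-z}}+\frac{{\mc E}_\infty-{\mc E}_1}{1-e^{z}} .
\]
A weight $\tau$ with $m=\tau(d)$ contributes $e^\tau(e^z+\dots+e^{mz})$ to the middle term if $m\ge0$. It contributes $-e^\tau(1+e^{-z}+\dots+e^{(m+1)z})$ if $m<0$. The last term is analogous. Taking moving parts gives (2).

The invariant part is $T^{\vir}Z_d+T^{\vir}Z_{d'}-TX$. On a projective scheme, the virtual class depends only on the $K$-theory class of the obstruction theory \cite{Si2}. This gives (1).
\end{proof}

\subsection{The series $I_a$}

For $a\in R$, define
\begin{equation}\label{eq:I}
I_a(q,z)=\sum_{d\in\Lambda^+}q^{\theta(d)}\,\ev_*\Big(\frac{a(\sigma+dz)}{e_d(\sigma,z)}\cap[Z_d]^{\vir}\Big)\in H[z,z^{-1}][[q]].
\end{equation}
Then $I_a|_{q=0}=\kappa(a)$. If $a$ is homogeneous, then $I_a$ is homogeneous of the same degree. The series $I_1$ is the small $I$-function of \cite{CK1,Zh}, with the Novikov variables specialized to powers of $q$.

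By the virtual localization formula \cite{GP,CKL} and Proposition \ref{fixed},
\begin{equation}\label{eq:pair}
\sum_kq^k\int_{[Q_k]^{\vir}}a({\mc P}_0)\,b({\mc P}_\infty)=\big(I_a(q,z),I_b(q,-z)\big).
\end{equation}

\begin{lemma}\label{taut}
The coefficients of $I_a$ lie in $H_0$.
\end{lemma}

\begin{proof}
Only case (B) needs an argument. Write $U=\bigoplus\chi_i$, and suppose that $w\in W^{\sst}\cap V_{d\ge0}$. Sections of the line bundle of $\chi_i$ on $Y$ extend to semi-invariants on $V$, because the unstable locus has codimension at least two. One of them is nonzero at $w$. As in Lemma \ref{finite}, this gives $\chi_i(d)\ge0$, so $U_{d\ge0}=U$.

Therefore $[Z_d]^{\vir}$ is the refined pull-back along $X\hookrightarrow Y$ of the smooth projective variety $(V^{\sst}\cap V_{d\ge0})/G_d$. The integrand in (\ref{eq:I}) is defined on that variety, and refined pull-back commutes with push-forward. So each term of (\ref{eq:I}) is restricted from $Y$.
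\end{proof}

\section{Comparison with the quantum connection}\label{sec4}

In this section we identify the series $I_a$ with solutions of the quantum connection.

\begin{thm}\label{thm4}
The operator $L$ preserves $H_0$. There are an integer $c$ and, for each homogeneous $a\in R$, a homogeneous polynomial $P_a\in H_0[q,z]$ of the same degree, such that $P_a|_{q=0}=\kappa(a)$ and
\begin{equation}\label{eq:birk}
I_a(q,z)=e^{cq/z}\,L(q,z)\,P_a(q,z).
\end{equation}
\end{thm}

\subsection{Wall-crossing}

Define $S(q,z)$ by the formula (\ref{eq:L}), with $0^+$-stable quasimap invariants \cite{CKM} in place of Gromov--Witten invariants. The big $J$-functions $J^\infty({\bf t})$ and $J^{0+}({\bf t})$ of the two theories satisfy
\[
z\partial_xJ^\infty|_{{\bf t}=0}=Lx,\qquad z\partial_xJ^{0+}|_{{\bf t}=0}=Sx\qquad(x\in H).
\]
We use Zhou's theorem \cite[Theorem 1.12.2]{Zh}. It applies to any affine variety with local complete intersection singularities whose semistable locus is smooth and equal to its stable locus. It states that
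\[
J^{0+}({\bf t})=J^\infty\big({\bf t}+\mu(q,-z)\big),\qquad \mu(q,z)=[zI_1-z]_+ ,
\]
where $[\,\cdot\,]_+$ retains the nonnegative powers of $z$.

The series $\mu$ is homogeneous of degree $1$ and divisible by $q$. Hence $\mu=cq\cdot1$ for some $c\in{\mb Q}$. The string equation gives $J^{0+}({\bf t})=e^{cq/z}J^\infty({\bf t})$. Differentiating, and using (\ref{eq:Lprop}), we obtain
\begin{equation}\label{eq:S}
S=e^{cq/z}L,\qquad (S(q,z)x,S(q,-z)y)=(x,y).
\end{equation}

\subsection{Polynomiality}

\begin{proof}[Proof of Theorem \ref{thm4}, Part I]
We follow the proof of the Birkhoff factorization in \cite[\S5.4]{CK1}, with one additional insertion. Consider the graph space of $0^+$-stable quasimaps of degree $k$ with one marked point. Let ${\mc G}_k$ be the substack on which the marked point lies over $\infty\in{\mb P}^1$, with the refined pull-back of the virtual class. It is proper, of virtual dimension $n+k$.

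Stability excludes rational tails without marked points. So the domain of a point of ${\mc G}_k$ is ${\mb P}^1$ with a chain of rational curves, possibly empty, attached at $\infty$. In particular, ${\mc P}_0$ is still defined. Let $\ev:{\mc G}_k\to X$ be evaluation at the marked point, and put
\[
P_a=\sum_kq^k\,\ev_*\big(a({\mc P}_0)\cap[{\mc G}_k]^{\vir}\big)\in H[z][[q]].
\]
This is homogeneous of degree $\deg a$, hence a polynomial, and $P_a|_{q=0}=\kappa(a)$.

The fixed loci of the ${\mc G}_k$ are of two kinds \cite[\S4]{CK1}. If the chain is empty, they are the schemes $Z_d$, with normal Euler class $e_d(\sigma,z)$. Otherwise they are the fibre products over $X$ of $Z_d$ with spaces of two-pointed $0^+$-stable quasimaps. The normal Euler class is then $e_d(\sigma,z)(-z-\psi)$, where the second factor comes from smoothing the node. Localization therefore gives
\[
(P_a,y)=\big(I_a(q,z),S(q,-z)y\big)\qquad(y\in H).
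\]
By (\ref{eq:S}), this says that $I_a=SP_a$, which is (\ref{eq:birk}).

Next we show, by induction on the power of $q$, that $S$ preserves $H_0$ and that every $P_a$ has coefficients in $H_0$. Suppose this is true modulo $q^k$, with $k\ge1$. By Lemma \ref{taut}, the coefficient of $q^k$ in $I_a=SP_a$ shows that
\[
S_k\kappa(a)+P_{a,k}\in H_0[z,z^{-1}].
\]
The first summand contains only negative powers of $z$, and the second only nonnegative powers. So each lies in $H_0[z,z^{-1}]$, which completes the induction.
\end{proof}

From now on we fix homogeneous $a_1,\dots,a_l\in R$ whose images under $\kappa$ form a basis of $H_0$. The difference $P_{a_i}-\kappa(a_i)$ involves only classes of degree less than $\deg a_i$. Therefore
\begin{equation}\label{eq:basis}
P_{a_1},\dots,P_{a_l}\ \text{ is a basis of $H_0[q,z]$ over ${\mb Q}[q,z]$.}
\end{equation}

\subsection{Integrality of the exponent}

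\begin{proof}[Proof of Theorem \ref{thm4}, Part II]
It remains to prove that $c\in{\mb Z}$. From (\ref{eq:I}) we have $I_{\theta a}=(zq\partial_q+c_1)I_a$. By (\ref{eq:Lprop}) and (\ref{eq:birk}), it follows that
\[
P_{\theta a}=(zq\partial_q+A(q)+cq)P_a .
\]
Also $P_1=1$, for degree reasons. So $P_{\theta^m}(1,0)$ is the $m$-th power of $c_1+c$ in the ring $(H,*_1)$.

By (\ref{eq:pair}) and (\ref{eq:S}),
\[
\big(P_{\theta^m}(q,z),P_{a_i}(q,-z)\big)=\sum_kq^k\int_{[Q_k]^{\vir}}\theta({\mc P}_0)^m\,a_i({\mc P}_\infty).
\]
By Lemma \ref{integral}, the coefficients on the right have a common denominator that does not depend on $m$. Set $q=1$ and $z=0$, and use (\ref{eq:basis}). We find that all quantum powers of $c_1+c$ lie in one lattice of $H_0$. Hence $c_1+c$ is integral over ${\mb Z}$. So is $c_1$, because $A(1)$ preserves a lattice. Their difference $c$ is then a rational algebraic integer.
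\end{proof}

\section{The $\mu_p$-fixed loci}\label{sec5}

In this section we prove the estimate on which Theorem \ref{main} rests.

\begin{thm}\label{thm5}
For homogeneous $a,b\in R$, the series
\[
\big(B\,I_a(F(q),1),\ I_b(q,-1)\big)
\]
is of Dwork type.
\end{thm}

\subsection{Multiplying the Lagrange multiplier by $p$}

Put $\Gamma_{\mc T}(\sigma)=\prod_{\tau\in{\mc T}}\Gamma_p(\tau(\sigma))$. On $Z_d$ this is the pull-back of $\Gamma_p(TX)$. The next proposition shows that the Frobenius transform of $I_a$ is a sum over the multipliers that are divisible by $p$.

\begin{prop}\label{iterate}
For $a\in R$ we have
\[
B\,I_a(F(q),1)=\sum_{d\in p\Lambda^+}q^{\theta(d)}\,\ev_*\Big(\frac{a\big((\sigma+d)/p\big)\,\Gamma_{\mc T}(\sigma+d)}{e_d(\sigma,1)}\cap[Z_d]^{\vir}\Big).
\]
\end{prop}

\begin{proof}
Set $z=1$. Let $[x]_m=\langle x\rangle_m$ for $m\ge0$, and $[x]_m=\langle x\rangle_m/x$ for $m<0$. Then $[x]_m=(x+m)[x]_{m-1}$ for all $m\in{\mb Z}$. We claim that
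\[
\frac{[px]_{pm}}{[x]_m}=(-p)^m\,\frac{\Gamma_p(px+pm)}{\Gamma_p(px)} .
\]
Both sides equal $1$ at $m=0$. By (\ref{eq:gamma}), both are multiplied by $p\prod_{j=1}^{p-1}(px+pm+j)$ when $m$ is replaced by $m+1$. This proves the claim.

For $\langle px\rangle_{pm}/\langle x\rangle_m$ the same formula holds, with an additional factor $p$ when $m<0$. Taking the product over the weights of ${\mc T}$ gives
\[
e_{pd}(\sigma,1)=p^{\nu(d)}(-p)^{\theta(d)}\,e_d(\sigma/p,1)\,\frac{\Gamma_{\mc T}(\sigma+pd)}{\Gamma_{\mc T}(\sigma)} .
\]

Recall that $Z_{pd}=Z_d$, with the same virtual class. Put $y(\sigma)=a(\sigma+d)/e_d(\sigma,1)$. The term indexed by $pd$ in the proposition is then
\[
F(q)^{\theta(d)}\ \Gamma_p(TX)\cup p^{-\nu(d)}\,\ev_*\big(y(\sigma/p)\cap[Z_d]^{\vir}\big).
\]
We have $y(\sigma/p)=p^{-\deg}y(\sigma)$, and the map $\ev_*(\,\cdot\cap[Z_d]^{\vir})$ raises degree by $\nu(d)$. So this term equals $F(q)^{\theta(d)}B\,\ev_*(y(\sigma)\cap[Z_d]^{\vir})$. Summing over $d$ finishes the proof.
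\end{proof}

\subsection{The fixed components and their dimension}

Consider the fixed locus of $\mu_p\subset{\mb T}$ in $Q_k$. Let ${\mc Q}_k$ be the part of it on which $\mu_p$ acts trivially on ${\mc P}_0$. This condition is open and closed, as one sees from the ranks of the isotypic subbundles in a faithful representation of $G$. So ${\mc Q}_k$ is a proper algebraic space. It carries an action of ${\mb T}'={\mb T}/\mu_p$, whose equivariant parameter is
\[
z'=pz .
\]
The bundle ${\mc P}_0$ is ${\mb T}'$-equivariant on ${\mc Q}_k$.

The $\mu_p$-invariant part of the obstruction theory of $Q_k$ is a ${\mb T}'$-equivariant perfect obstruction theory on ${\mc Q}_k$, by the argument of \cite[Proposition 1]{GP}. It is the usual obstruction theory for quasimaps with domain $[{\mb P}^1/\mu_p]$. Let $N$ be the non-invariant part of $T^{\vir}|_{{\mc Q}_k}$.

By Proposition \ref{fixed}(3), the torus-fixed locus of ${\mc Q}_k$ consists of those $Z_d\times_XZ_{d'}$ with $d\in p\Lambda^+$. Their virtual classes are the same as before. Their virtual normal bundle in $Q_k$ is the sum of $N$ and their virtual normal bundle in ${\mc Q}_k$.

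\begin{lemma}\label{dim}
Every connected component of ${\mc Q}_k$ has virtual dimension at most $k/p+C_0$, where $C_0=\dim V+\dim U+\dim G$.
\end{lemma}

\begin{proof}
At a point of ${\mc Q}_k$, the bundles on ${\mb P}^1$ associated with $V$, $U$ and ${\mf g}$ split into $\mu_p$-equivariant line bundles. On each of these, $\mu_p$ acts trivially on the fibre over $0$. For such a line bundle of degree $m$, the invariant part of the Euler characteristic is $\lfloor m/p\rfloor+1$, which differs from $m/p$ by at most $1$. The signed sum of the degrees is $k$.
\end{proof}

\subsection{Integration of $p$-adic classes}

Fix a connected component ${\mc Z}$ of ${\mc Q}_k$, of virtual dimension $D$.

\begin{defn}
A formal sum $\omega=\sum_{m\ge0}\omega_m$ is \emph{$C$-admissible} if each $\omega_m$ is a finite linear combination of monomials of degree $m$ in Chern classes of ${\mb T}'$-equivariant vector bundles on ${\mc Z}$, with coefficients of valuation at least $-\lambda m-C$.
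\end{defn}

The product of a $C$-admissible sum and a $C'$-admissible sum is $(C+C')$-admissible. We evaluate all equivariant classes at $z'=p$, that is, at $z=1$.

\begin{lemma}\label{estimate}
Let $\omega$ be $C$-admissible.
\begin{enumerate}
\item The series $\int_{\mc Z}\omega:=\sum_m\int_{[{\mc Z}]^{\vir}}\omega_m\big|_{z'=p}$ converges, and its valuation is at least $-\lambda\max(D,0)-C$.
\item On each component $Z$ of the torus-fixed locus, the series $\omega|_Z:=\sum_m\omega_m|_{Z,\,z'=p}$ converges in $H^*(Z;{\mb C}_p)$. Restriction is multiplicative, and $\int_{\mc Z}\omega$ is given by the virtual localization formula at $z'=p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{integral} to ${\mb T}'$. The $m$-th term in (1) vanishes if $m<D$. Otherwise its valuation is at least $-\lambda m-C+(m-D)$. Since $\lambda<1$, this bound increases to infinity with $m$. Its smallest value is attained at $m=\max(D,0)$, which gives (1).

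On $Z$, a monomial of degree $m$ restricts to $\sum_{i\le\dim Z}\alpha_i\,z'^{\,m-i}$, with $\alpha_i$ an integral class of degree $i$. At $z'=p$ this is divisible by $p^{m-\dim Z}$. So $\omega|_Z$ converges, again because $\lambda<1$, and restriction is multiplicative. Finally, apply the localization formula to each $\omega_m$ and sum over $m$. There are only finitely many $Z$, and the contribution of each is a continuous linear function of the restricted class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm5}]
Every ${\mb T}$-equivariant vector bundle on ${\mc Z}$ splits as $\bigoplus_{j=0}^{p-1}{\mc E}_j\otimes{\mb C}_j$. Here ${\mb C}_j$ is the character with first Chern class $jz$, and the ${\mc E}_j$ are ${\mb T}'$-equivariant. In particular, $N=\sum_{j=1}^{p-1}N_j\otimes{\mb C}_j$ for virtual ${\mb T}'$-equivariant bundles $N_j$. We define four admissible sums, and compute their restrictions to $Z_d\times_XZ_{d'}$ by Proposition \ref{fixed}.

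\smallskip
(i) Let $\omega^{(1)}=p^{-\deg a}a({\mc P}_0)$. It is $C_a$-admissible for a constant $C_a$ depending only on $a$ and $p$. It restricts to $a((\sigma+d)/p)$.

\smallskip
(ii) Let $\omega^{(2)}$ be the class $\Gamma_p$ of the bundle associated with ${\mc P}_0$ and the representation $V\oplus U^\vee\oplus{\mf g}^\vee$. Monomial symmetric functions are integral polynomials in the elementary ones. So $\omega^{(2)}$ is $0$-admissible, by Lemma \ref{gamma}. Since $\Gamma_p(-y)=\Gamma_p(y)^{-1}$, it restricts to $\Gamma_{\mc T}(\sigma+d)$.

\smallskip
(iii) By the splitting above, the Chern classes of any bundle associated with ${\mc P}_\infty$ are integral polynomials in $z$ and in Chern classes of ${\mb T}'$-equivariant bundles. Write $b({\mc P}_\infty)$ in these terms and replace the explicit variable $z$ by $1$. The result $\omega^{(3)}$ is $C_b$-admissible for a constant $C_b$ depending only on $b$ and $p$. It restricts to $b(\sigma'-d')$.

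\smallskip
(iv) Let
\[
\omega^{(4)}=\prod_{j=1}^{p-1}\Big(j^{-{\rm rk}N_j}\sum_{m\ge0}j^{-m}c_m(-N_j)\Big).
\]
Each $j$ is a $p$-adic unit, so $\omega^{(4)}$ is $0$-admissible. On the fixed locus, a Chern root $x$ of $N_j$ is a multiple of $p$ plus a nilpotent class, and the geometric series for $(j+x)^{-1}$ converges. So $\omega^{(4)}$ restricts to the inverse of the equivariant Euler class of $N$ at $z=1$.

\smallskip
Put $\omega=\omega^{(1)}\omega^{(2)}\omega^{(3)}\omega^{(4)}$, and let $\Theta_k$ be the sum of $\int_{\mc Z}\omega$ over the components ${\mc Z}$ of ${\mc Q}_k$. Lemma \ref{dim}, Lemma \ref{estimate}(1) and the ultrametric inequality give
\[
v(\Theta_k)\ge-\lambda k/p-\lambda C_0-C_a-C_b .
\]
Thus $\sum_k\Theta_kq^k$ is of Dwork type.

We now compute this series by Lemma \ref{estimate}(2). The factor $\omega^{(4)}$ combines with the inverse Euler class of the normal bundle in ${\mc Q}_k$ to give the inverse Euler class of the normal bundle in $Q_k$. Hence
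\[
\sum_k\Theta_kq^k=\sum_{\substack{d\in p\Lambda^+\\ d'\in\Lambda^+}}q^{\theta(d)+\theta(d')}\int_{[Z_d\times_XZ_{d'}]^{\vir}}\frac{a\big((\sigma+d)/p\big)\,\Gamma_{\mc T}(\sigma+d)}{e_d(\sigma,1)}\cdot\frac{b(\sigma'-d')}{e_{d'}(\sigma',-1)} .
\]
By Proposition \ref{fixed}(1), Proposition \ref{iterate} and (\ref{eq:I}), the right side equals $\big(BI_a(F(q),1),I_b(q,-1)\big)$.
\end{proof}

\section{Overconvergence}\label{sec6}

In this section we assemble the preceding results and check the hypotheses in the examples.

\subsection{Proof of Theorem \ref{main}}

The operator $L$ preserves $H_0$ by Theorem \ref{thm4}. By (\ref{eq:Lprop}) it also preserves the orthogonal complement $H_{\van}$, and so does $A$. Cup product with a class in $H_0$ preserves both summands of (\ref{eq:lef}). If the class has positive degree, it annihilates $H_{\van}$, which is concentrated in a single degree. So $\Phi$ preserves both summands, and we treat them separately.

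First consider $H_0$. By (\ref{eq:birk}) and (\ref{eq:Phi}),
\begin{align*}
B\,I_{a_i}(F(q),1)&=e^{cF(q)}\,L(q,1)\,\Phi(q)\,P_{a_i}(F(q),1),\\
I_{a_j}(q,-1)&=e^{-cq}\,L(q,-1)\,P_{a_j}(q,-1).
\end{align*}
Pairing these two equations and using (\ref{eq:Lprop}), we get
\[
\big(\Phi(q)P_{a_i}(F(q),1),\ P_{a_j}(q,-1)\big)=E(q)^c\,\big(BI_{a_i}(F(q),1),\ I_{a_j}(q,-1)\big).
\]
The right side is of Dwork type, by Theorem \ref{thm5} and because $c\in{\mb Z}$. By (\ref{eq:basis}), each of the families $P_{a_i}(F(q),1)$ and $P_{a_j}(q,-1)$ is a basis of $H_0[q]$ over ${\mb Q}[q]$. The pairing is nondegenerate on $H_0$. Hence the entries of $\Phi|_{H_0}$ are of Dwork type.

Now suppose $H_{\van}\neq0$. For degree reasons, $A(q)$ acts on $H_{\van}$ as $q$ times a constant operator. This operator commutes with monodromy, by deformation invariance of Gromov--Witten invariants. It is therefore a rational scalar $\epsilon$. Since $A(1)$ preserves a lattice, $\epsilon\in{\mb Z}$. On $H_{\van}$ we thus have $L(q,1)=e^{\epsilon q}$ and $B=p^{-n/2}$. It follows that
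\[
\Phi|_{H_{\van}}=p^{-n/2}E(q)^{-\epsilon},
\]
which is of Dwork type.

Finally, $v(\pi)-\lambda/p=(p-1)/p^2$. This gives the stated radius of convergence in $t=q/\pi$. \qed

\subsection{Proof of Corollary \ref{cor}}

(1) Let $V$ be the space of representations of the given dimension vector, let $G$ be the product of the general linear groups modulo scalars, and let $U=0$. The canonical stability condition is $\theta=\det V$. Stable representations have trivial stabilizer in $G$, and the quotient is projective because the quiver is acyclic. So case (A) applies.

(2) Consider flags of dimensions $k_1<\dots<k_m$ in ${\mb C}^N$. Put $k_0=0$ and $k_{m+1}=N$, and take
\[
G=\prod_{i=1}^mGL_{k_i},\qquad V=\bigoplus_{i=1}^m{\mb C}^{k_i}\otimes({\mb C}^{k_{i+1}})^\vee .
\]
Write $k=k_m$. Let $U=0$ in type $A$, let $U=\Lambda^2{\mb C}^k$ in type $C$, and let $U={\rm Sym}^2{\mb C}^k$ in type $B$. The last summand of $V$ parametrizes $k$-tuples of vectors in ${\mb C}^N$, and we let $s$ be the Gram matrix of the tuple.

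In types $B$ and $C$ we have $2k\le N$, with $N$ odd in type $B$. The isotropic $k$-tuples of rank $j$ form an irreducible smooth variety of dimension
\[
j(N-j)-\tfrac12j(j\pm1)+jk,
\]
with the upper sign in type $B$. This is strictly increasing in $j\le k$, and for $j=k$ it equals $Nk-\dim U$. At tuples of rank $k$ the map $s$ is a submersion. So $W$ is an irreducible, generically reduced complete intersection, and hence is reduced.

The coefficient of the $i$-th determinant in $\theta$ is $k_{i+1}-k_{i-1}$, except that $k\pm1$ is subtracted for $i=m$ in types $B$ and $C$. All these coefficients are positive. So a point is semistable exactly when all of its matrices have maximal rank, and $X$ is the flag variety. By Borel's presentation, its rational cohomology is generated by the Chern classes of the tautological subbundles. So case (A) applies.

(3) and (4). Present $Y$ as a quotient of a vector space $V$ in the standard way. The character $\theta$ is ample on $Y$, so it defines the usual semistable locus. Ample line bundles on these $Y$ are very ample. We check that the unstable locus has codimension greater than the number $r$ of equations.

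For ${\rm Gr}(k,N)$ this codimension is $N-k+1$. For toric $Y$ it is the least size of a primitive collection. Each primitive collection determines a nonzero effective class $\beta$ with $-K_Y\cdot\beta$ at most the size of the collection \cite{Ba}. By ampleness, $-K_Y\cdot\beta\ge1+\sum D_i\cdot\beta\ge r+1$.

Every component of $W$ has codimension at most $r$, so none lies in the unstable locus. Thus $W$ is the closure of the smooth connected variety $W^{\sst}$. It is a generically reduced complete intersection, and hence is reduced. So Hypothesis \ref{hyp} holds, and case (B) applies. \qed

\end{document}
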